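\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}

\def \C {{\mathbb C}}
\def \Q {{\mathbb Q}}
\def \R {{\mathbb R}}
\def \Z {{\mathbb Z}}
\def \HH {{\mathbb H}}
\def \cA {{\mathcal A}}
\def \cL {{\mathcal L}}
\def \cR {{\mathcal R}}
\def \d {\,{\rm d}}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\li}{li}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Oscillations in the prime geodesic theorem]
{Large oscillations in the prime geodesic theorem in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the remainder in the prime geodesic theorem is $\gg x^{n-2}$ in absolute value, on a set of positive lower density, for every orientable arithmetic hyperbolic manifold of dimension $n\ge 4$ other than the triality manifolds of dimension $7$. Thus square-root cancellation fails in every dimension $n\ge 4$, the exponent $\frac34(n-1)$ stated in the literature is false for $n\ge 6$, and the classical exponent of DeGeorge cannot be lowered by more than $\frac12+\frac1{2n}$. The cause is that the norms of closed geodesics are not uniformly distributed modulo $1$. We determine their limiting distribution.
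\end{abstract}

\subjclass[2020]{11F72, 11M36, 22E40, 37A17}
\keywords{Prime geodesic theorem, Omega results, Arithmetic hyperbolic manifolds, Holonomy}
\maketitle

\section{Introduction and main results}

Let $Y=\Gamma\backslash\HH^n$ be a hyperbolic manifold of finite volume. A hyperbolic conjugacy class $[\gamma]$ of $\Gamma$ corresponds to an oriented closed geodesic of length $\ell(\gamma)$ and norm $N(\gamma)={\rm e}^{\ell(\gamma)}$. Write $\Lambda(\gamma)$ for the length of the underlying primitive geodesic $\gamma_0$. The prime geodesic theorem \cite{GW} states that
\begin{equation}\label{PGT}
\Psi(x):=\sum_{N(\gamma)\le x}\Lambda(\gamma)\sim \frac{x^{n-1}}{n-1},
\end{equation}
the sum being over hyperbolic classes. A basic problem is to find the size of the remainder that is left after the secondary terms coming from small eigenvalues have been removed.

For closed manifolds, DeGeorge \cite{DeG} obtained an upper bound with exponent
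\begin{equation}\label{DeG}
(n-1)\Big(1-\frac1{2n}\Big)=n-\frac32+\frac1{2n},
\end{equation}
which gives the familiar values $\frac34$ for $n=2$ and $\frac53$ for $n=3$. For manifolds with cusps the exponent $\frac34(n-1)$ was stated by Park \cite{Park} and by Avdispahi\'c and Gu\v si\'c \cite{AG}. The Selberg zeta function of a closed manifold satisfies the Riemann hypothesis up to finitely many exceptions, and this suggests the exponent $\frac12(n-1)+\varepsilon$, as is conjectured for the modular surface \cite{Iwaniec}. The omega results of Hejhal \cite{Hejhal} for $n=2$ and of Nakasuji \cite{Nakasuji} for $n=3$ are of this square-root size, up to a factor $x^{o(1)}$. For $n\ge4$ we know of no lower bound in the literature with an exponent larger than $\frac12(n-1)$.

In this paper we prove that on arithmetic manifolds of dimension $n\ge 4$ the remainder is often as large as $x^{n-2}$. This answers the question of square-root cancellation negatively in all these dimensions. The mechanism is simple. In $SO(n,1)$ we have
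\begin{equation}\label{trace}
\tr\gamma=N(\gamma)+N(\gamma)^{-1}+\tr m(\gamma),
\end{equation}
where $m(\gamma)\in SO(n-1)$ is the holonomy of $\gamma$, defined up to conjugacy. If $\tr\gamma$ is an integer, then $N(\gamma)$ is close to $-\tr m(\gamma)$ modulo $1$. The holonomies are equidistributed \cite{SW}, but the trace of a random rotation is not uniform modulo $1$. Hence the number of norms in an interval of bounded length fluctuates by a positive proportion of its expected value. For a general arithmetic group the traces are irrational and may lie in several square classes over the field of definition. We use Ratner's theory to show that these classes cannot cancel one another.

\subsection{Assumptions}\

Let $G=SO_0(n,1)\subset M_{n+1}(\R)$. Throughout the paper we make the following assumptions.
\begin{enumerate}
\item[(A1)] $n\ge4$, and $\Gamma$ is a torsion-free lattice in $G$.
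\item[(A2)] There are a totally real field $k\subset\R$ of degree $d$, a central simple $k$-algebra $\cA$ with a $k$-linear involution $*$, and an isomorphism
$$
\cA\otimes_\Q\R\cong M_{n+1}(\R)^d,\qquad z\mapsto(z_1,\dots,z_d),
$$
whose first factor belongs to the inclusion $k\subset \R$. The involution becomes the Lorentzian adjoint on the first factor and the transpose on the others. We regard $\cA$ as a subring of $M_{n+1}(\R)$ by means of $z\mapsto z_1$.
\item[(A3)] $\Gamma$ is commensurable with $G\cap\mathcal O$ for an order $\mathcal O$ of $\cA$.
\end{enumerate}

\begin{remark}
The split algebras $\cA$ give the lattices defined by quadratic forms, and the others give those defined by skew-Hermitian forms over quaternion algebras. For $n\ge4$ these are all the arithmetic lattices in $G$, except for those arising from triality when $n=7$; see \cite{LM}. We do not require $Y$ to be compact or $\Gamma$ to be a congruence group.
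\end{remark}

\subsection{Set-up and results}\

Put $\Gamma_0:=\Gamma\cap\cA$, which is a subgroup of finite index in $\Gamma$. Write $e(x):={\rm e}^{2\pi{\rm i}x}$ and
$$
H_m(\xi):=\int_{SO(m)}e(-\xi\tr u)\d u,
$$
where Haar measures on compact groups have total mass $1$. The lower density of a set $\mathscr E\subset[1,\infty)$ is $\liminf_{X\to\infty}X^{-1}{\rm meas}(\mathscr E\cap[1,X])$.

We begin with the Fourier coefficients of the sequence of norms.

\begin{theorem}\label{thm1}
Assume {\rm (A1)--(A3)}. For every real $\xi$ the limit
$$
\kappa(\xi):=\lim_{x\to\infty}\frac1{\Psi(x)}\sum_{N(\gamma)\le x}\Lambda(\gamma)\,e(\xi N(\gamma))
$$
exists, and it vanishes unless $\xi^2\in k$. For every nonzero integer $j$,
\begin{equation}\label{kappa}
\kappa(j)=\frac{H_{n-1}(j)\,H_{n+1}(j)^{d-1}}{[\Gamma:\Gamma_0]}.
\end{equation}
This number is nonzero for all $j\ge j_0(n)$.
\end{theorem}

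A single nonzero coefficient forces many intervals of bounded length to contain too few norms.

\begin{theorem}\label{thm2}
Assume {\rm (A1)--(A3)}. Let $\xi>0$ be such that $\kappa:=|\kappa(\xi)|\ne0$, and put $h:=1/(2\xi)$. Then the set $\mathscr E$ of all $x\ge1$ with
\begin{equation}\label{deficit}
\Psi(x+h)-\Psi(x)\le\Big(1-\frac{\kappa}{\pi}\Big)h\,x^{n-2}
\end{equation}
has lower density at least $\kappa/(2\pi)$.
\end{theorem}

Our main result follows. Its first part holds for any reasonable choice of main term.

\begin{theorem}\label{thm3}
Assume {\rm (A1)--(A3)}.

{\rm (i)} There is a constant $c=c(\Gamma)>0$ with the following property. For every real $C^1$ function $M$ with $M'(x)\sim x^{n-2}$, the inequality
$$
|\Psi(x)-M(x)|\ge c\,x^{n-2}
$$
holds on a set of lower density at least $c$.

{\rm (ii)} Suppose that $Z(s):=\sum_{[\gamma]}\Lambda(\gamma)N(\gamma)^{-s}$ continues meromorphically to a neighborhood of the half-line $[n-2,\infty)$. Let $M(x)$ be the sum of the residues of $Z(s)x^s/s$ on this half-line. Then
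$$
\Psi(x)-M(x)=\Omega_\pm\big(x^{n-2}\big).
$$
\end{theorem}

\begin{remark}
(i) The function $Z$ is the logarithmic derivative of the Ruelle zeta function. The hypothesis of part (ii) therefore holds for all closed manifolds \cite{Fried}, and for the manifolds with cusps treated in \cite{GP}.

(ii) For a closed manifold satisfying (A1)--(A3), the true exponent of the remainder now lies between $n-2$ and the number \eqref{DeG}. We do not prove that it equals $n-2$. Our argument says nothing about non-arithmetic manifolds or about the triality case.
\end{remark}

Several ideas in the proofs come from earlier work. Integrality of traces was used by Selberg to bound the remainder in Weyl's law from below on arithmetic surfaces; see \cite{Hejhal}. The passage from mixing to closed geodesics is the method of Margulis \cite{Margulis}, which was applied to holonomies in \cite{MMO}. Ratner's theorem is applied to a group of affine maps, much as in \cite{EM}. Finally, we isolate one frequency with a nonnegative kernel. This device is due to Heath-Brown and Tsang \cite{HBT}, and was applied to local means by Lau, Liu and Wu \cite{LLW}.

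\section{Applications}

\subsection{Counting primitive geodesics}
Let $\pi_\Gamma(x)$ be the number of primitive hyperbolic classes of norm at most $x$. The statements in \cite{Park} and \cite{AG} imply a formula of the shape
\begin{equation}\label{claim}
\pi_\Gamma(x)=\sum_i\pm\li(x^{s_i})+O(x^{\theta}),
\end{equation}
with finitely many real $s_i$ and with $\theta=\frac34(n-1)$. The later paper \cite{AS} works with larger exponents, but we are not aware of an earlier counterexample.

For $x$ in the set $\mathscr E$ of Theorem~\ref{thm2} we have
$$
\pi_\Gamma(x+h)-\pi_\Gamma(x)\le\frac{\Psi(x+h)-\Psi(x)}{\log x}\le\Big(1-\frac\kappa\pi\Big)\frac{hx^{n-2}}{\log x}.
$$
If $P'(x)\sim x^{n-2}/\log x$, then $\pi_\Gamma-P$ therefore drops by at least $(\kappa/\pi+o(1))hx^{n-2}/\log x$ between $x$ and $x+h$. Its absolute value is at least half of this amount at one of the two points. Since Theorem~\ref{thm1} supplies an admissible $\xi$, we obtain the following result.

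\begin{theorem}\label{thm4}
Assume {\rm (A1)--(A3)}, and let $P$ be a real $C^1$ function with $P'(x)\sim x^{n-2}/\log x$. Then
$$
|\pi_\Gamma(x)-P(x)|\gg_\Gamma \frac{x^{n-2}}{\log x}
$$
on a set of positive lower density. In particular \eqref{claim} is false for every $\theta<n-2$, even if a set of finite logarithmic measure is excluded.
\end{theorem}

Indeed, by \eqref{PGT} the sum in \eqref{claim} would have leading term $\li(x^{n-1})$, so it could be taken as $P$. Note that $\frac12(n-1)<n-2$ for $n\ge4$ and that $\frac34(n-1)<n-2$ for $n\ge6$. Examples with cusps are given by the torsion-free subgroups of finite index in $G\cap M_{n+1}(\Z)$.

\subsection{Norms modulo one}
By Weyl's criterion, \eqref{kappa} gives the limiting distribution of the norms modulo $1$. With probability $1/[\Gamma:\Gamma_0]$ it is that of $-\tr u$, where $u$ is a random element of $SO(n-1)\times SO(n+1)^{d-1}$. With the remaining probability it is uniform.

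For even $n$ we always have $\Gamma_0=\Gamma$, by Lemma~\ref{lem1} below. For instance, if $n=4$ and $k=\Q$, then
$$
\kappa(j)=\frac1\pi\int_0^\pi e(-2j\cos\vartheta)(1-\cos\vartheta)\d\vartheta=J_0(4\pi j)+{\rm i}J_1(4\pi j),
$$
so that $|\kappa(1)|=0.22\ldots$ for every such $\Gamma$. Here the main term of $\Psi(x)$ has order $x^3$, and the remainder is often of order at least $x^2$.

\section{Preparation}

This section contains five lemmas for the proof of Theorem~\ref{thm1}. From now on we write
$$
D:=n-1,\qquad U:=SO(n+1)^{d-1},\qquad V:=M_{n+1}(\R)^d,
$$
and $\Tr z:=\tr z_1+\dots+\tr z_d$ for $z\in V$.

\begin{lemma}\label{lem1}
{\rm (i)} Every $\gamma\in\Gamma$ can be written as $\gamma=ru$ with $u\in\cA^\times$, $r\in\R$ and $r^2\in k$. We have $r\in k$ if and only if $\gamma\in\Gamma_0$, and this is always the case when $n$ is even.

{\rm (ii)} The group $\Gamma_0$ lies in an order $\cR$ of $\cA$, and $\Tr\cR\subset\Z$.

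{\rm (iii)} The map $\delta\mapsto(\delta_2,\dots,\delta_d)$ sends $\Gamma_0$ onto a dense subgroup of $U$.
\end{lemma}

\begin{proof}
Choose a normal subgroup $\Gamma_1$ of finite index in $\Gamma$ with $\Gamma_1\subset\mathcal O$. By the Borel density theorem $\Gamma_1$ spans $M_{n+1}(\R)$ over $\R$, so it spans $\cA$ over $k$. Thus conjugation by $\gamma\in\Gamma$ is an automorphism of the $k$-algebra $\cA$, and the Skolem--Noether theorem gives $\gamma=ru$. From $1=\gamma^*\gamma=r^2u^*u$ we get $r^{2}\in\cA\cap\R=k$. Clearly $\gamma\in\cA$ if and only if $r\in k$. Also $r^{-n-1}=\det u\in k$, which forces $r\in k$ for even $n$. This proves (i).

Let $\cR$ be the span of $\Gamma_0$ over the ring of integers of $k$. It is a ring which spans $\cA$. It is finitely generated over $\Z$, because $\Gamma_0$ is a finite union of cosets of $\Gamma_1$. So $\cR$ is an order, and (ii) follows.

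An element $\delta\in\Gamma_0$ satisfies $\delta^*\delta=1$ and has reduced norm $1$, so $(\delta_2,\dots,\delta_d)\in U$. Moreover $\Gamma_0$ is an arithmetic subgroup of ${\rm Res}_{k/\Q}SO(\cA,*)$. This group is connected and almost $\Q$-simple, and its real points are not compact. Hence $\Gamma_0$ is Zariski dense in it \cite{Borel}, and its image is Zariski dense in $U$. Since closed subgroups of $U$ are algebraic, we obtain (iii).
\end{proof}

\begin{lemma}\label{lem2}
For each $m\ge3$, we have $H_m(j)\ne0$ for all large integers $j$.
\end{lemma}

\begin{proof}
A point $u\in SO(m)$ is critical for the trace if and only if $\tr(uX)=0$ for all skew-symmetric $X$, that is, if and only if $u$ is symmetric. So there is one critical manifold for each even $p\in[0,m]$. It is the Grassmannian of involutions whose $(-1)$-eigenspace has dimension $p$. At such a point
$$
\tr(u\exp X)=m-2p-\tfrac12\|X_+\|^2+\tfrac12\|X_-\|^2+O(\|X\|^3),
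$$
where $X_\pm$ are the diagonal blocks of $X$ on the $(\pm1)$-eigenspaces of $u$. The Hessian is thus nondegenerate in the normal directions, with $\alpha_p=\binom{m-p}2$ negative and $\beta_p=\binom p2$ positive eigenvalues. The critical values are integers, so the method of stationary phase gives
$$
H_m(j)=\sum_{p\ {\rm even}}c_p\,j^{-(\alpha_p+\beta_p)/2}\Big\{e\Big(\frac{\alpha_p-\beta_p}8\Big)+O\Big(\frac1j\Big)\Big\}
$$
for positive integers $j$, with constants $c_p>0$.

Now $\alpha_p+\beta_p=\binom m2-p(m-p)$ is smallest when $p$ is nearest to $m/2$. If $m\not\equiv2\pmod4$, there is just one such even $p$, and its term dominates. If $m\equiv2\pmod 4$, there are two, namely $p=m/2\mp1$, and then $\alpha_p-\beta_p=\pm(m-1)$. The two phases have the same real part $\cos(\pi(m-1)/4)$, which is nonzero since $m-1$ is odd. So the leading terms do not cancel.
\end{proof}

Let $a_t$ be a one-parameter group of translations along a geodesic through a base point $o\in\HH^n$. It has isotropic eigenvectors $e_\pm$ with eigenvalues ${\rm e}^{\pm t}$, and it fixes their orthogonal complement. For a bounded function $\varphi$ on $\Gamma$ and a bounded compactly supported function $F$ on $G\times G$, put
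$$
\cL_t(\varphi;F):=\sum_{\gamma\in\Gamma}\varphi(\gamma)\int_GF(\gamma ya_{-t},\,y)\d y.
$$
The number of $\gamma$ for which $\gamma g$ lies in a given compact set is bounded uniformly in $g\in G$. Hence
\begin{equation}\label{Lbound}
\cL_t(\varphi;F)\ll\|\varphi\|_\infty\|F\|_\infty
\end{equation}
uniformly in $t$, for $F$ supported in a fixed compact set. We say that $\varphi$ \emph{has mean} $\mu$ if
$$
\lim_{t\to\infty}\cL_t(\varphi-\mu;f_1\otimes f_2)=0\qquad\text{for all }f_1,f_2\in C_c(G).
$$
By \eqref{Lbound} and the Stone--Weierstrass theorem, the same limit then holds for all $F\in C_c(G\times G)$.

We shall use two known refinements of \eqref{PGT}. For continuous $\eta:\R\to\C$ and for $f\in C_c(Y)$, we have
\begin{align}
\sum_{N(\gamma)\le x}\Lambda(\gamma)\,\eta(\tr m(\gamma))&=\frac{x^D}{D}\Big(\int_{SO(n-1)}\eta(\tr u)\d u+o(1)\Big),\label{hol}\\
\sum_{N(\gamma)\le x}\ \int_{\gamma_0}f&=\frac{x^D}{D}\Big(\frac1{\vol Y}\int_Yf+o(1)\Big).\label{equi}
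\end{align}
The first is due to Sarnak and Wakayama \cite{SW}; for the second see \cite{Roblin}. Both are also contained in \cite{MMO}. They are usually stated for primitive classes, but the other classes contribute only $O(x^{D/2}\log x)$.

\begin{lemma}\label{lem3}
Let $\varphi$ be a bounded class function on $\Gamma$ with mean $0$, and let $\eta:\R\to\C$ be continuous. Then
$$
\sum_{N(\gamma)\le x}\Lambda(\gamma)\varphi(\gamma)\,\eta(\tr m(\gamma))=o(x^D).
$$
\end{lemma}

\begin{proof}
Fix $w\in C_c(\R)$ and $\chi\in C_c(\HH^n)$. For hyperbolic $z\in G$ put
$$
W_t(z):=w(\ell(z)-t)\,\eta(\tr m(z))\int_{{\rm axis}(z)}\chi,
$$
and put $W_t(z):=0$ for all other $z$. Our first aim is to show that
\begin{equation}\label{aim}
\sum_{\gamma\in\Gamma}\varphi(\gamma)W_t(\gamma)=o({\rm e}^{Dt}).
\end{equation}

We claim that $W_t(ga_ty^{-1})$ converges as $t\to\infty$, locally uniformly in $(g,y)$, to a continuous function. It is enough to show that $W_t(z_t)$ has a limit depending only on $(g,y)$ whenever $z_t=g_ta_ty_t^{-1}$ and $(g_t,y_t)\to(g,y)$. The matrices ${\rm e}^{-t}z_t$ and ${\rm e}^{-t}z_t^{-1}$ tend to matrices of rank one with images $\R ge_+$ and $\R ye_-$. Both limits have spectral radius
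$$
\tau=|\langle ge_+,ye_-\rangle/\langle e_+,e_-\rangle|.
$$
If $\tau=0$, then the spectral radius of $z_t$ is $o({\rm e}^t)$, and $W_t(z_t)=0$ for large $t$. If $\tau>0$, then $z_t$ is eventually hyperbolic and $\ell(z_t)-t\to\log\tau$. Its axis tends to the geodesic joining the distinct boundary points $\R ye_-$ and $\R ge_+$. To treat the holonomy we use the identity
$$
\tr(\wedge^2z)=1+2\cosh\ell(z)\,\tr m(z)+\tr(\wedge^2m(z)).
$$
Since ${\rm e}^{-t}\wedge^2a_t$ converges, so does ${\rm e}^{-t}\tr(\wedge^2z_t)$, and hence so does $\tr m(z_t)$. This proves the claim.

If $W_t(z)\ne0$, then the distance from $o$ to $zo$ is $t+O(1)$. By the Cartan decomposition, $z\in Ba_tB^{-1}$ for a compact set $B$ independent of $t$. For every compact neighborhood $\Omega$ of the identity we have
\begin{equation}\label{volume}
\vol(\Omega\cap a_{-t}\Omega a_t)\asymp_\Omega{\rm e}^{-Dt}\qquad(t\ge0).
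\end{equation}
For small $\Omega$ this is seen in Bruhat coordinates, and the general case follows by a finite covering. Fix one such $\Omega$, and choose $f\in C_c(G)$ with $f\ge0$ and $f=1$ on $B\Omega$. Put
$$
K_t(z):={\rm e}^{Dt}\int_Gf(zya_{-t})f(y)\d y.
$$
Then
$$
K_t(ga_ty^{-1})={\rm e}^{Dt}\int_Gf(ga_tua_{-t})f(yu)\d u.
$$
By \eqref{volume}, these functions of $(g,y)$ are uniformly bounded and equicontinuous on compact sets, and $K_t\ge c_0>0$ on $Ba_tB^{-1}$. Define
$$
F_t(g,y):=f(g)f(y)\,\frac{W_t(ga_ty^{-1})}{\max\{K_t(ga_ty^{-1}),c_0\}}.
$$
When $g=\gamma ya_{-t}$ we have $ga_ty^{-1}=\gamma$. Therefore
$$
\cL_t(\varphi;F_t)={\rm e}^{-Dt}\sum_{\gamma\in\Gamma}\varphi(\gamma)W_t(\gamma).
$$
By the claim and the Arzel\`a--Ascoli theorem, every sequence $t\to\infty$ has a subsequence along which $F_t$ converges uniformly to an element of $C_c(G\times G)$. Since $\varphi$ has mean $0$, \eqref{aim} now follows from \eqref{Lbound}.

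Let $\overline\chi:=\sum_{\gamma\in\Gamma}\chi\circ\gamma$, viewed as a function on $Y$. The centralizer of a hyperbolic element of $\Gamma$ is generated by the corresponding primitive element. Collecting \eqref{aim} by conjugacy classes, we get
$$
\sum_{[\gamma]}\varphi(\gamma)\,w(\ell(\gamma)-t)\,\eta(\tr m(\gamma))\int_{\gamma_0}\overline\chi=o({\rm e}^{Dt}).
$$
Given $\varepsilon>0$, choose $\chi$ with $0\le\overline\chi\le1$ and $\int_Y(1-\overline\chi)<\varepsilon$. By \eqref{PGT} and \eqref{equi}, replacing $\int_{\gamma_0}\overline\chi$ by $\Lambda(\gamma)$ changes the sum by $O(\varepsilon{\rm e}^{Dt})$ for large $t$. So the same estimate holds with the weight $\Lambda(\gamma)$. Finally take $0\le w\le1$ supported in $(-\infty,0]$ and equal to $1$ on $[-1/\varepsilon,-\varepsilon]$. By \eqref{PGT}, replacing $w$ by the indicator function of $(-\infty,0]$ again costs $O(\varepsilon{\rm e}^{Dt})$. The lemma follows with $t=\log x$.
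\end{proof}

The last two lemmas compute means on a single coset of $\Gamma_0$.

\begin{lemma}\label{lem4}
Let $\rho$ be a homomorphism from $\Gamma_0$ onto a dense subgroup of a compact Lie group $C$, let $\Phi$ be a continuous function on $C$, and let $\gamma_1\in\Gamma$. Put $\varphi(\gamma_1\delta):=\Phi(\rho(\delta))$ for $\delta\in\Gamma_0$, and $\varphi:=0$ outside $\gamma_1\Gamma_0$. Then $\varphi$ has mean $[\Gamma:\Gamma_0]^{-1}\int_C\Phi$.
\end{lemma}

\begin{proof}
Embed $\Gamma_0$ in $G\times C$ by $\delta\mapsto(\delta,\rho(\delta))$. As $\rho(\Gamma_0)$ is dense, $G$ acts ergodically on $\Gamma_0\backslash(G\times C)$. By the Howe--Moore theorem \cite{HM} this action is mixing. Put
$$
\Theta(g,c):=\sum_{\delta\in\Gamma_0}f_1(\gamma_1\delta g)\,\Phi(\rho(\delta)c),
$$
so that $\cL_t(\varphi;f_1\otimes f_2)=\int_Gf_2(y)\Theta(ya_{-t},1)\d y$. The function $\Theta$ is continuous in $c$, uniformly in $g$. With an arbitrarily small error we may therefore average $c$ over a neighborhood of $1$, and then mixing gives
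$$
\lim_{t\to\infty}\cL_t(\varphi;f_1\otimes f_2)=\frac1{\vol(\Gamma_0\backslash G)}\int_Gf_1\int_Gf_2\int_C\Phi.
$$
In the same way $\cL_t(1;f_1\otimes f_2)$ tends to $\vol(\Gamma\backslash G)^{-1}\int_Gf_1\int_Gf_2$. Comparing the two limits proves the lemma.
\end{proof}

For the next lemma we need the following theorems of Ratner \cite{Ratner} and Shah \cite[Theorem 1.4]{Shah}. Let $\Delta$ be a lattice in a connected Lie group $L$, and let $\iota:G\to L$ be an embedding. Then the closure of the orbit $\Delta\iota(G)$ in $\Delta\backslash L$ is $\Delta S$, where $S\supset\iota(G)$ is a closed connected subgroup in which $\Delta\cap S$ is a lattice. Further, if $\nu$ is the $S$-invariant probability measure on this closure, then
\begin{equation}\label{Shah}
\lim_{t\to\infty}\int_Gf(y)\,\Theta(\Delta\iota(ya_{-t}))\d y=\int_Gf\int\Theta\d\nu
\end{equation}
for all $f\in C_c(G)$ and $\Theta\in C_c(\Delta\backslash L)$. Shah's theorem concerns absolutely continuous measures on the expanding horospherical subgroup and integer $t$. Averaging over the base point gives the form \eqref{Shah}. Real $t$ is allowed because the translates of $\Theta$ by $\iota(a_s)$, $|s|\le1$, form a compact family.

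\begin{lemma}\label{lem5}
Let $\gamma_1=ru\in\Gamma$ be as in Lemma~\ref{lem1}, and let $\xi$ be a real number with $\xi r\notin k$. Put $\varphi(\gamma):=e(\xi\tr\gamma)$ on $\gamma_1\Gamma_0$, and $\varphi:=0$ elsewhere. Then $\varphi$ has mean $0$.
\end{lemma}

\begin{proof}
Write $V=V_1\oplus V'$, where $V_1=M_{n+1}(\R)$ is the first factor. The group $G\times U$ acts on $V$ by left multiplication. Consider the group of affine maps
$$
L:=(G\times U)\ltimes V=(G\ltimes V_1)\times(U\ltimes V')
$$
and its lattice $\Delta:=\Gamma_0\ltimes\cR$. Let $v:=\xi\gamma_1\in V_1$, and let $\iota(g)\in G\ltimes V_1$ be the map $z\mapsto gz+(1-g)v$, which fixes $v$. Let $S$ and $\nu$ be as above. We shall prove that $S$ contains all translations by $V_1$.

The group $\iota(G)$ acts trivially on the Lie algebra of $U\ltimes V'$, and it has no nonzero fixed vector in that of $G\ltimes V_1$. By complete reducibility, $S=S_1\times S'$ with $S_1\subset G\ltimes V_1$ and $S'\subset U\ltimes V'$. As $S_1$ contains $\iota(G)$, it consists of the maps
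$$
z\mapsto gz+b,\qquad g\in G,\quad b\in(1-g)v+W,
$$
for some $G$-invariant subspace $W\subset V_1$. Since $G$ spans $M_{n+1}(\R)$, the space $W$ is a left ideal. The matrices $g-1$ span a nonzero two-sided ideal, hence all of $M_{n+1}(\R)$. So the pairs $(g-1,b)$ attached to the elements of $S_1$ span the space
$$
\mathcal B:=\{(z,\,w-zv):z\in M_{n+1}(\R),\ w\in W\}.
$$

The group $S_1$ is generated by unipotent elements. By the Borel density theorem \cite[\S4.7]{Morris}, it lies in the Zariski closure of the lattice $\Delta\cap S$. Thus $\mathcal B$ is already spanned by the pairs attached to the first components of elements of $\Delta\cap S$. These pairs belong to $\cA\times\cA$. Hence $\mathcal B$ is defined over $k$, as a subspace of $(\cA\times\cA)\otimes_k\R$. It contains
$$
(1,-v)=(1,0)-\xi r\,(0,u),
$$
and $1$ and $\xi r$ are linearly independent over $k$. It follows that $(0,u)\in\mathcal B$, that is, $u\in W$. Since $u$ is invertible, $W=V_1$, as asserted.

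For $l\in L$, let $g_l\in G$ be the first component of its linear part, and define
$$
\Theta(\Delta l):=\sum_{\delta\in\Gamma_0}f_1(\gamma_1\delta g_l)\,e\big(\Tr(\delta\cdot l(v))\big).
$$
This is well defined because $\Tr\cR\subset\Z$, and it belongs to $C_c(\Delta\backslash L)$. We have $\iota(g)(v)=v$ and $\Tr(\delta v)=\xi\tr(\gamma_1\delta)$. So \eqref{Shah} gives
$$
\cL_t(\varphi;f_1\otimes f_2)=\int_Gf_2(y)\,\Theta(\Delta\iota(ya_{-t}))\d y\longrightarrow\int_Gf_2\int\Theta\d\nu.
$$
If $l$ is multiplied on the right by the translation by $w\in V_1$, then the term of index $\delta$ in $\Theta$ is multiplied by $e(\tr(\delta g_lw))$. This is a nontrivial character of $w$. The averages of $\Theta$ over large balls in $V_1$ therefore tend to $0$, pointwise and boundedly. As $\nu$ is $V_1$-invariant, we conclude that $\int\Theta\d\nu=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

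Fix $\xi\in\R$. We first show that $\gamma\mapsto e(\xi\tr\gamma)$ has a mean $\mu(\xi)$, by treating each coset $\gamma_1\Gamma_0$ separately. Write $\gamma_1=ru$ as in Lemma~\ref{lem1}.

If $\xi r\notin k$, the coset contributes $0$ by Lemma~\ref{lem5}. If $\xi r\in k$, then $b:=\xi\gamma_1$ lies in $\cA$, and for $\delta\in\Gamma_0$ we have
\begin{equation}\label{split}
e(\xi\tr(\gamma_1\delta))=e(\Tr(b\delta))\prod_{2\le i\le d}e(-\tr(b_i\delta_i)).
\end{equation}
Choose a positive integer $q$ with $qb\in\cR$. The first factor on the right depends only on $\delta$ modulo $q\cR$. So \eqref{split} is a continuous function of the image of $\delta$ in the compact group $(\cR/q\cR)^\times\times U$. Lemma~\ref{lem4} applies, with $C$ the closure of the image of $\Gamma_0$. Hence $\mu(\xi)$ exists. Since $r^2\in k$, it vanishes unless $\xi^2\in k$.

If $\xi=j$ is a nonzero integer, only the coset $\Gamma_0$ contributes. On this coset we may take $b=j$, and then $e(\Tr(b\delta))=1$. Lemmas~\ref{lem1}(iii) and~\ref{lem4} give
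\begin{equation}\label{mu}
\mu(j)=\frac{H_{n+1}(j)^{d-1}}{[\Gamma:\Gamma_0]}.
\end{equation}

By \eqref{trace},
$$
e(\xi N(\gamma))=e(\xi\tr\gamma)\,e(-\xi\tr m(\gamma))+O_\xi(N(\gamma)^{-1}).
$$
The error term contributes $o(x^D)$ to the sum in the theorem. Apply Lemma~\ref{lem3} with $\varphi(\gamma)=e(\xi\tr\gamma)-\mu(\xi)$ and $\eta(y)=e(-\xi y)$, and then use \eqref{hol}. We obtain
\begin{align*}
\sum_{N(\gamma)\le x}\Lambda(\gamma)e(\xi N(\gamma))
&=\mu(\xi)\sum_{N(\gamma)\le x}\Lambda(\gamma)e(-\xi\tr m(\gamma))+o(x^D)\\
&=\mu(\xi)H_{n-1}(\xi)\frac{x^D}D+o(x^D).
\end{align*}
Thus $\kappa(\xi)=\mu(\xi)H_{n-1}(\xi)$. The remaining assertions follow from \eqref{mu} and Lemma~\ref{lem2}.

\section{Proof of Theorem~\ref{thm2}}

Consider the normalized local mean
$$
R(x):=\frac{\Psi(x+h)-\Psi(x)}{h\,x^{D-1}}\ge0.
$$
For any fixed real $\beta$, Theorem~\ref{thm1}, \eqref{PGT} and partial summation give
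$$
\sum_{N(\gamma)\le X}\Lambda(\gamma)N(\gamma)^{1-D}e(\beta N(\gamma))=\kappa(\beta)X+o(X).
$$
A class $[\gamma]$ is counted in $R(x)$ exactly when $N(\gamma)-h\le x<N(\gamma)$. In this range $x^{1-D}=N(\gamma)^{1-D}(1+O(1/N(\gamma)))$. By \eqref{PGT}, the classes with $X<N(\gamma)\le X+h$ contribute $o(X)$ to $\int_1^XR(x)\d x$. Hence
\begin{equation}\label{Rcoeff}
\lim_{X\to\infty}\frac1X\int_1^XR(x)e(\beta x)\d x=\frac{\kappa(\beta)}h\int_0^he(-\beta y)\d y.
\end{equation}
The right side equals $1$ for $\beta=0$, and it has modulus $a:=2\kappa/\pi$ for $\beta=\xi$.

Let $\vartheta$ be the argument of the latter value, and put
$$
K(x):=1-\cos(2\pi\xi x-\vartheta).
$$
Then $0\le K\le2$, the mean value of $K$ is $1$, and \eqref{Rcoeff} gives
$$
\lim_{X\to\infty}\frac1X\int_1^X(1-R(x))K(x)\d x=a.
$$
The set $\mathscr E$ is defined by $R(x)\le1-a/2$. The integrand is at most $2$ on $\mathscr E$, because $R\ge0$, and it is at most $aK(x)/2$ elsewhere. So the lower density of $\mathscr E$ is at least $a/4=\kappa/(2\pi)$.

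\section{Proof of Theorem~\ref{thm3}}

By Theorem~\ref{thm1} there is a positive integer $\xi$ with $\kappa(\xi)\ne0$. Let $\kappa$, $h$ and $\mathscr E$ be as in Theorem~\ref{thm2}, and put $E:=\Psi-M$.

(i) We have $M(x+h)-M(x)\sim hx^{n-2}$. So \eqref{deficit} gives
$$
E(x)-E(x+h)\ge\Big(\frac\kappa\pi+o(1)\Big)hx^{n-2}\qquad(x\in\mathscr E,\ x\to\infty).
$$
For large $x\in\mathscr E$, the inequality $|E(y)|\ge\frac17\kappa h\,y^{n-2}$ therefore holds at $y=x$ or at $y=x+h$. The set of such $y$ has lower density at least $\kappa/(4\pi)$. Since $h\le\frac12$, we may take $c=\frac17\kappa h$.

(ii) By \eqref{PGT}, the rightmost real pole of $Z(s)$ is a simple pole at $n-1$ with residue $1$. Thus $M'(x)\sim x^{n-2}$, and part (i) applies. By partial integration it yields
\begin{equation}\label{lower}
\int_1^\infty\frac{|E(x)|}{x^{n-1+\sigma}}\d x\ge\frac{c^2+o(1)}\sigma\qquad(\sigma\to0^+),
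\end{equation}
where the integral may be infinite.

For large $s$, the integral $\int_1^\infty E(x)x^{-s-1}\d x$ equals $Z(s)/s$ minus the principal parts of $Z(s)/s$ on $[n-2,\infty)$. It therefore continues holomorphically to a neighborhood of this half-line. Suppose that, for one choice of sign and some $\varepsilon>0$, the function
$$
E_1(x):=\varepsilon x^{n-2}\mp E(x)
$$
is nonnegative for all large $x$. By Landau's theorem, the abscissa of convergence of the Mellin transform of an eventually nonnegative function is a singular point. Hence $\int_1^\infty E_1(x)x^{-s-1}\d x$ converges for $s=n-2+\sigma$ with $\sigma>0$, and it equals $\varepsilon/\sigma+O(1)$ as $\sigma\to0^+$. Since $|E(x)|\le E_1(x)+\varepsilon x^{n-2}$ for large $x$, the left side of \eqref{lower} is at most $2\varepsilon/\sigma+O(1)$. So $\varepsilon\ge c^2/2$. We have proved that
$$
\limsup_{x\to\infty}\frac{\pm E(x)}{x^{n-2}}\ge\frac{c^2}2
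$$
for both signs, as required.

\begin{thebibliography}{99}

\bibitem{AG}
M. Avdispahi\'c \& D\v z. Gu\v si\'c,
\textit{On the error term in the prime geodesic theorem},
Bull. Korean Math. Soc. {\bf 49} (2012), 367--372.

\bibitem{AS}
M. Avdispahi\'c \& Z. \v Sabanac,
\textit{Gallagherian prime geodesic theorem in higher dimensions},
Bull. Malays. Math. Sci. Soc. {\bf 43} (2020), 3019--3026.

\bibitem{Borel}
A. Borel,
\textit{Density and maximality of arithmetic subgroups},
J. Reine Angew. Math. {\bf 224} (1966), 78--89.

\bibitem{DeG}
D. L. DeGeorge,
\textit{Length spectrum for compact locally symmetric spaces of strictly negative curvature},
Ann. Sci. \'Ecole Norm. Sup. {\bf 10} (1977), 133--152.

\bibitem{EM}
N. D. Elkies \& C. T. McMullen,
\textit{Gaps in $\sqrt n$ mod $1$ and ergodic theory},
Duke Math. J. {\bf 123} (2004), 95--139.

\bibitem{Fried}
D. Fried,
\textit{The zeta functions of Ruelle and Selberg. I},
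Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986), 491--517.

\bibitem{GW}
R. Gangolli \& G. Warner,
\textit{Zeta functions of Selberg's type for some noncompact quotients of symmetric spaces of rank one},
Nagoya Math. J. {\bf 78} (1980), 1--44.

\bibitem{GP}
Y. Gon \& J. Park,
\textit{The zeta functions of Ruelle and Selberg for hyperbolic manifolds with cusps},
Math. Ann. {\bf 346} (2010), 719--767.

\bibitem{HBT}
D. R. Heath-Brown \& K.-M. Tsang,
\textit{Sign changes of $E(T)$, $\Delta(x)$, and $P(x)$},
J. Number Theory {\bf 49} (1994), 73--83.

\bibitem{Hejhal}
D. A. Hejhal,
\textit{The Selberg trace formula for $PSL(2,\R)$, Vol. I},
Lecture Notes in Math. {\bf 548}, Springer, 1976.

\bibitem{HM}
R. E. Howe \& C. C. Moore,
\textit{Asymptotic properties of unitary representations},
J. Funct. Anal. {\bf 32} (1979), 72--96.

\bibitem{Iwaniec}
H. Iwaniec,
\textit{Prime geodesic theorem},
J. Reine Angew. Math. {\bf 349} (1984), 136--159.

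\bibitem{LLW}
Y.-K. Lau, J. Liu \& J. Wu,
\textit{Local behavior of arithmetical functions with applications to automorphic $L$-functions},
arXiv preprint, 2016.

\bibitem{LM}
J.-S. Li \& J. J. Millson,
\textit{On the first Betti number of a hyperbolic manifold with an arithmetic fundamental group},
Duke Math. J. {\bf 71} (1993), 365--401.

\bibitem{Margulis}
G. A. Margulis,
\textit{On some aspects of the theory of Anosov systems},
Springer, 2004.

\bibitem{MMO}
G. Margulis, A. Mohammadi \& H. Oh,
\textit{Closed geodesics and holonomies for Kleinian manifolds},
Geom. Funct. Anal. {\bf 24} (2014), 1608--1636.

\bibitem{Morris}
D. W. Morris,
\textit{Ratner's theorems on unipotent flows},
University of Chicago Press, 2005.

\bibitem{Nakasuji}
M. Nakasuji,
\textit{Prime geodesic theorem via the explicit formula of $\Psi$ for hyperbolic $3$-manifolds},
Proc. Japan Acad. Ser. A {\bf 77} (2001), 130--133.

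\bibitem{Park}
J. Park,
\textit{Ruelle zeta function and prime geodesic theorem for hyperbolic manifolds with cusps},
Casimir force, Casimir operators and the Riemann hypothesis, de Gruyter, 2010, pp. 89--104.

\bibitem{Ratner}
M. Ratner,
\textit{Raghunathan's topological conjecture and distributions of unipotent flows},
Duke Math. J. {\bf 63} (1991), 235--280.

\bibitem{Roblin}
T. Roblin,
\textit{Ergodicit\'e et \'equidistribution en courbure n\'egative},
M\'em. Soc. Math. Fr. {\bf 95} (2003).

\bibitem{SW}
P. Sarnak \& M. Wakayama,
\textit{Equidistribution of holonomy about closed geodesics},
Duke Math. J. {\bf 100} (1999), 1--57.

\bibitem{Shah}
N. A. Shah,
\textit{Limit distributions of expanding translates of certain orbits on homogeneous spaces},
Proc. Indian Acad. Sci. Math. Sci. {\bf 106} (1996), 105--125.

\end{thebibliography}
\end{document}
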